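\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cF}{\mathcal F}\newcommand{\cN}{\mathcal N}\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}\newcommand{\cE}{\mathcal E}\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\bD}{\mathbb D}\newcommand{\bB}{\mathbb B}\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}\newcommand{\sn}{\mathsf n}\newcommand{\ca}{\check a}
\newcommand{\eps}{\varepsilon}\newcommand{\1}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Op}{Op}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\tr}{Tr}

\begin{document}
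\title[Bogoliubov theory at all energies]{Bogoliubov Theory in the Gross-Pitaevskii Limit:\\ the Whole Spectrum with Optimal Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the eigenvalues of a Bose gas in the Gross-Pitaevskii regime with Bogoliubov's prediction, one by one and without any energy threshold. The relative error is $O(N^{-1/2+\alpha})$ for every $\alpha>0$, uniformly over the spectrum, and this fails in general for $\alpha=0$. Below the critical energy for condensation we also find the leading correction. It shows that, up to logarithms, the absolute error vanishes for energies up to $N^{5/6}$ and no further.
\end{abstract}
\maketitle

\section{Introduction}

We study $N$ bosons on the unit torus $\Lambda=\mathbb R^3/\mathbb Z^3$, with Hamilton operator
\begin{equation}
H_N=\sum_{i=1}^N-\Delta_i+\sum_{i<j}V_N(x_i-x_j),\qquad V_N(x)=N^2V(Nx),
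\end{equation}
on $L^2_s(\Lambda^N)$. Throughout, $V\in L^2(\mathbb R^3)$ is non-negative, radial and compactly supported, with scattering length $\fa>0$. Let $E_N=\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of $H_N$. Bogoliubov \cite{bog} predicted that $\lambda_j-E_N\simeq\mu_j$, where $0=\mu_1\le\mu_2\le\dots$ lists, with multiplicity, the numbers
\[
\sum_{p\in2\pi\mathbb Z^3\setminus\{0\}}n_p\sqrt{|p|^4+16\pi\fa p^2},\qquad n_p\in\mathbb N_0,\quad\sum_pn_p\le N .
\]

The leading order of $E_N$ and condensation in the ground state go back to \cite{LY,LSY,LS}. Bogoliubov's prediction was first proved in \cite{BBCS}, for $V\in L^3$, with error $N^{-1/4}(1+\Theta^3)$ below a threshold $\Theta$. Hainzl, Schlein and Triay \cite{HST} gave a shorter proof under our assumptions, with error $N^{-1/17}\Theta$ for $\Theta\le N^{1/17}$. Traps were treated in \cite{NT,BSS}, more singular scalings in \cite{Br}, and non-radial potentials of infinite range in \cite{RT}, with error $N^{-\kappa}\Theta$ for $\Theta\le N^\kappa$, $\kappa<1/13$. The next order of $E_N$ was found in \cite{COSS}. All these results concern energies below a small power of $N$. At higher energies there are asymptotics for the free energy \cite{DS,HHNST}, which do not resolve individual eigenvalues.

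Our main result removes the threshold and identifies the best exponent.

\begin{theorem}\label{thm:main}
(i) For every $\alpha>0$ there is $C>0$ such that, for all large $N$ and all $j\ge1$,
\begin{equation}\label{eq:main}
|\lambda_j-E_N-\mu_j|\le CN^{-1/2+\alpha}\mu_j .
\end{equation}
(ii) If $\fa=\pi(7+\sqrt{145})/4$, there are $c>0$ and infinitely many $j$ with
\[
\limsup_{N\to\infty}\frac{N^{1/2}(\lambda_j-E_N-\mu_j)}{\mu_j^{3/2}}\le-c .
\]
In particular, \eqref{eq:main} is in general false for $\alpha=0$.
\end{theorem}

More can be said in the condensed phase. Set $c_*=\zeta(3/2)(6\pi\zeta(5/2))^{-3/5}$. A typical state with energy $\mu$ has $c_*\mu^{3/5}$ excited particles, as long as this number is below $N$.

\begin{theorem}\label{thm:corr}
Let $\alpha,\kappa>0$. Uniformly in all $j$ with $c_*\mu_j^{3/5}\le(1-\kappa)N$,
\begin{equation}\label{eq:corr}
\lambda_j-E_N=\mu_j-\frac{4\pi\fa c_*^2}{N}\,\mu_j^{6/5}+O\Big(N^\alpha\Big[\frac{\mu_j^{3/5}}{\sqrt N}+\frac{\mu_j}N\Big]\Big).
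\end{equation}
If $\mu_j\ge N^\alpha$, the factor $N^\alpha$ can be replaced by $(\log N)^C$.
\end{theorem}

{\it Remarks.} 1) In this range, $\lambda_j-E_N-\mu_j$ tends to zero if $\mu_j\le N^{5/6}(\log N)^{-C}$, and to $-\infty$ if $\mu_j\ge N^{5/6}(\log N)^{C}$. The coefficient in \eqref{eq:corr} agrees with the interaction term $4\pi\fa(2N^2-N_0^2)/N$ in the free energy \cite{DS}, where $N_0$ is the size of the condensate.

2) At and above the critical energy we do not determine the correction. There we prove that it is $O(N+N^{-1}\mu_j\log N)$.

3) A remark in \cite{COSS} announces an error $O((\log N)^{1/2}/N)$ at bounded energies. By Theorem \ref{thm:main}(ii), such a bound requires the exclusion of resonant scattering lengths. We do not claim that \eqref{eq:main} is optimal for every $\fa$.

Let us describe the proof. First we eliminate high momenta by completing squares, following an idea of \cite{FS,Br}. We truncate the pair field inside the squares, so that no a priori bound on the number of excitations is needed. The remaining Hamiltonian is not close to a quadratic one on all states of a given energy. We show that it is close outside a subspace of negligible relative dimension. For this we use coherent states and relative entropy as in \cite{LNR}, and a splitting of the field into a Gaussian part and a shift, inspired by \cite{BG}. Finally, we show that the Bogoliubov levels are so dense that the exceptional subspace hardly moves the $j$-th eigenvalue. Part (ii) of Theorem \ref{thm:main} comes from a resonance of Beliaev's cubic vertex \cite{Bel}.

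\section{Fock space formalism}

By \cite[Section 3, Lemma 2]{HST}, there is a real even sequence $(\varphi_p)_{p\neq0}$ such that, with $f=1+\check\varphi$ and $w=V_Nf$,
\[
2p^2\varphi_p=-\hat w_p,\qquad\|\varphi\|_1\lesssim1,\qquad g:=N\hat w_0=8\pi\fa+O(N^{-1}).
\]
Since $w$ is even and supported in $|x|\lesssim1/N$, it follows that
\begin{equation}\label{eq:w}
|\hat w_p|\lesssim\frac1N,\quad|\hat w_p-\hat w_0|\lesssim\frac{p^2}{N^3},\quad\sum_pp^2\varphi_p^2\lesssim\frac1N,\quad\int V_Nf^2=\hat w_0-2\sum_pp^2\varphi_p^2 .
\end{equation}
Replacing $8\pi\fa$ by $g$ multiplies $\mu_j$ by $1+O(1/N)$, which does not affect our theorems. We therefore put
\[
\eps_p=\sqrt{|p|^4+2gp^2},\qquad E_*=\frac g2(N-1)+\frac12\sum_{p\ne0}\Big[\eps_p-p^2-g+\frac{g^2}{2p^2}\Big].
\]

Let $\cF$ be the Fock space over the non-zero momenta, with number operator $\cN$, kinetic energy $\cK$ and field $\ca_x=\sum_{p\neq0}e^{ipx}a_p$. As in \cite{LNSS}, we identify $L^2_s(\Lambda^N)$ with $\cF^{\le N}$. The $\mu_j$ are the eigenvalues of $\bB=\sum\eps_pa_p^\dagger a_p$ on $\cF^{\le N}$. Writing $\av{X}=\av{\Psi,X\Psi}$, we have
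\[
\av{H_N}=\av{\cK}+\frac12\iint V_N(x-y)\|\cA_{xy}\Psi\|^2,\qquad\cA_{xy}=s+t(\ca_x+\ca_y)+\ca_x\ca_y,
\]
where $s=\sqrt{(N-\cN)(N-\cN-1)}$ and $t=\sqrt{(N-1-\cN)_+}$. For a field $X_x$ with Fourier coefficients $\hat X_k$ we write $\|X\Psi\|^2=\int\|X_x\Psi\|^2dx$. We denote by $\sn(X,\lambda)$ the largest dimension of a subspace on which the form $X$ is at most $\lambda$.

We use $P=\sqrt N$ and two parameters $\ell,K$ satisfying
\[
\ell\ge C_0,\qquad K\ge\ell^{C_0},\qquad K^3\le\ell N,
\]
with $C_0$ large. The notation $X\preceq Y$ means $X\le\ell^CY$, with $C$ independent of $C_0,\ell,K,N$. Momenta $0<|p|\le K$ are called low, and there are $M\asymp K^3$ of them. Momenta $|p|>K$ are called high. Accordingly, $\cF=\cF_l\otimes\cF_h$, $\cN=\cN_l+\cN_h$ and $\ca_x=\psi_x+\chi_x$. The part of $\chi_x$ with $|p|\le P/2$ is denoted by $\chi'_x$. We set $\cM=\cN+M$ and $\cM_l=\cN_l+M$.

We identify $z\in\mathbb C^M$ with the function $z(x)=\sum z_pe^{ipx}$. With the coherent states $|z\rangle\in\cF_l$, let $\Op(\ff)=\pi^{-M}\int\ff(z)|z\rangle\langle z|dz$. This map preserves positivity and
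\begin{equation}\label{eq:AW}
\Op(\ff)^\dagger\Op(\ff)\le\Op(|\ff|^2),\quad\psi_x\Op(\ff)=\Op(z(x)\ff),\quad\Op(\|z\|_2^2)=\cM_l .
\end{equation}
If $\ff(e^{i\theta}z)=e^{ik\theta}\ff(z)$, then $\Op(\ff)$ lowers $\cN_l$ by $k$. On $\{\cN_l=m\}$, the variable $\|z\|_2^2$ has a Gamma distribution with parameter $m+M$. Our errors will involve
\[
\cQ=\Op(\|z\|_4^4),\qquad\cR=(NK^3\cM_l)^{-1/2}\cQ,\qquad F=(K^3\cM/N)^{1/2}.
\]
We have $\cQ\ge\cM_l^2$ and $\cQ\ge\int\psi_x^{\dagger2}\psi_x^2$. Radial integration and $\|z\|_\infty^2\lesssim K\|\nabla z\|_2^2$ give
\begin{equation}\label{eq:R}
\frac{\cM_l}{\sqrt N}\lesssim\cR\lesssim\Big(\frac{\cM_l}{NK^3}\Big)^{1/2}\Op(\|z\|_\infty^2),\qquad\Op(\|z\|_\infty^2)\lesssim K(\cK_l+K^5).
\end{equation}
On $\cF^{\le N}$ we have $\cM\preceq N$ and $F\preceq K^{3/2}$. Both $\cM$ and $F$ change by a bounded factor when $\cN$ changes by one. We move their powers through creation and annihilation operators without comment.

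Finally, let $G_x=s+2t\psi_x+\psi_x^2$. On $\cF_l^{\le N}$, where $\cN=\cN_l$, we define $U=\int G_x^\dagger G_x$. This is the contact interaction of $N$ particles with momenta $|p|\le K$, zero included. With $S=\int\psi_x^2$, $\cC=\int\psi_x^\dagger\psi_x^2$ and $b_K=\frac12\sum_{\rm low}(p^2+g-\eps_p)=O(K)$, we set
\[
A_0=\cK_l+\frac g{2N}U-\frac g2(N-1)+b_K,\qquad B=\cK_l+g\cN_l+g\re S+b_K .
\]
The operator $B$ on $\cF_l$ is unitarily equivalent to $\sum_{\rm low}\eps_pa_p^\dagger a_p$. As forms on $\cF_l^{\le N}$,
\begin{equation}\label{eq:A0B}
A_0-B=\frac g{2N}\Big[\cN_l-3\cN_l^2+\int\psi_x^{\dagger2}\psi_x^2+2\re(s-N)S+4\re\sqrt{N-\cN_l}\,\cC\Big].
\end{equation}

\section{Renormalization of high momenta}

Let $L=\ell^2\sqrt N$. Let $\Pi_K$ be a smooth Fourier multiplier with values in $[0,1]$, equal to one for $|k|\le2K$ and to zero for $|k|\ge4K$, uniformly bounded on $L^4$. We truncate $\psi_x^2$ by setting
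\[
\vartheta_x=\Op\big(\Pi_K[z^2\min(1,L/|z|)](x)\big),\qquad\cY=\Op\Big(\int y(z(x))dx\Big),
\]
where $y(z)=|z|^2(|z|-L)_+^2$. From \eqref{eq:AW} and $[\psi_x,\psi_x^\dagger]=M$,
\begin{equation}\label{eq:theta}
\|\vartheta\Psi\|^2\le L^2\av{\cM_l},\quad\|(\psi^2-\vartheta)\Psi\|^2\le\av\cY,\quad\|\psi^\dagger\vartheta\Psi\|^2\preceq N\av\cQ .
\end{equation}
The pair field
\[
\Theta_x=N+\Theta'_x=s+2t(\psi_x+\chi'_x)+\vartheta_x
\]
contains only momenta $|k|\le P/2$, and
\begin{equation}\label{eq:Theta}
\|\Theta'\Psi\|^2\preceq N\av\cM,\qquad|\av{\hat\Theta'_0}|\lesssim\av\cM .
\end{equation}

Put $\tilde w_p=\hat w_0$ for $|p|\le5K$ and $\tilde w_p=\hat w_p$ otherwise. For $K<|p|\le P$, let
\[
e_p=\tfrac12\big(p^2+g+\sqrt{(p^2+g)^2-N^2\tilde w_p^2}\big),\qquad\nu_p=N\tilde w_p/(2e_p).
\]
For $|p|>P$, let $e_p=p^2$ and $\nu_p=-N\varphi_p$. Then $|\nu_p+N\varphi_p|\lesssim|p|^{-4}$. The operators $c_p=a_p+\nu_pa_{-p}^\dagger$ are, up to normalization, annihilation operators on $\cF_h$. With $\eta_p=\varphi_p\1(|p|>P)$ and $\omega_p=\min(p^2,P^{3/2}|p|^{1/2})$, we define $\bD=\sum_{\rm high}\omega_pc_p^\dagger c_p$ and
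\[
\cS(\Psi)=\sum_{\rm high}e_p\Big\|c_p\Psi-\eta_p\sum_qa_q^\dagger\hat\Theta'_{p+q}\Psi\Big\|^2+\frac12\iint V_N(x-y)\|(\cA_{xy}-f(x-y)\Theta_y)\Psi\|^2 .
\]

\begin{proposition}\label{prop:ren}
For $\Psi\in\cF^{\le N}$,
\begin{equation}\label{eq:ren}
\Big|\av{H_N-E_*-A_0}+\frac g{2N}\|(\psi^2-\vartheta)\Psi\|^2-\cS(\Psi)\Big|\le\frac18\av\bD+\ell^C\av\cR .
\end{equation}
Moreover, for a suitable $C_1$, we have on $\cF^{\le N}$
\begin{equation}\label{eq:lower}
H_N-E_*\ge A+\frac14\bD,\qquad A:=A_0-\frac g{2N}\cY-\ell^{C_1}\cR .
\end{equation}
\end{proposition}

Let $\cE=K^{-1/2}\bD+\cR$. We call a term negligible if its modulus is $\preceq\av\cE$. Let $\cN_>$ count the particles with $|p|>P/2$.

\begin{lemma}\label{lm:neg}
(a) The expectations of $F\cN_h$, $N^{-1/2}\cM$, $K\cN_>$ and $N^{-1}F^{-1}\cQ$ are negligible.

(b) Let $|\gamma_{pq}|\lesssim1$ and $Z_p=\sum_{|q|>K}\gamma_{pq}a_q^\dagger\hat\Theta'_{p+q}\Psi$. Define $X_p$ by
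\[
\|Z_p\|^2=\sum_{|q|>K}|\gamma_{pq}|^2\|\hat\Theta'_{p+q}\Psi\|^2+X_p .
\]
Then $N^{-2}\sum_{|p|>K}p^{-2}|X_p|$ is negligible. The same holds with $\Theta$ in place of $\Theta'$, if we sum over $|p|>P$.
\end{lemma}

\begin{proof}
Let $J\in\{1,F,\cM\}$. We insert $a_{\pm p}=c_{\pm p}-\nu_pa_{\mp p}^\dagger$ and use $|\nu_p|\lesssim p^{-2}\ll1$ to get
\begin{equation}\label{eq:weight}
\sum_\pm\|J^{1/2}a_{\pm p}\Psi\|^2\lesssim\Big(\max_{\cN\le N+1}J\Big)\sum_\pm\|c_{\pm p}\Psi\|^2+|p|^{-4}\av J .
\end{equation}
Thus $F\cN_h\le\ell^CK^{-1/2}\bD+CK^{-1}F$ and $\cN_>\lesssim N^{-1}\bD+N^{-1/2}$. Also $F\lesssim N^{-1/2}\cM\lesssim\cR+F\cN_h$ by \eqref{eq:R}, and $N^{-1}F^{-1}\cQ\le\cR$. This gives (a).

For (b), put $m_k=(|k|+K)^2$. By the commutation relations and Cauchy-Schwarz,
\[
|X_p|\lesssim\sum_{q,q'}\|a_{q'}\hat\Theta'_{p+q}\Psi\|\,\|a_q\hat\Theta'_{p+q'}\Psi\|\le\sum_{q,q'}\frac{m_{p+q}}{m_{p+q'}}\|a_{q'}\hat\Theta'_{p+q}\Psi\|^2 .
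\]
Since $\sum_pp^{-2}m_{p+q}^{-1}\lesssim|q|^{-1}$, we find
\begin{align*}
N^{-2}\sum_pp^{-2}|X_p|&\lesssim N^{-2}\sum_{k,\,|q|>K}\frac{m_k}{|q|}\|a_q\hat\Theta'_k\Psi\|^2\\
&\preceq\frac KN\av{\cM\cN_h}+\frac1{NK}\sum_{K<|k|\le P}k^2\|\cM^{1/2}a_k\Psi\|^2 .
\end{align*}
The first term is $\preceq\av{F\cN_h}$. By \eqref{eq:weight}, the second is $\preceq K^{-1}\av\bD+N^{-1/2}\av\cM$. If $|p|>P$, only $|q|>P/2$ occur, and the constant $N$ in $\Theta$ adds at most $CK^2P^{-1}\av{\cN_>}$.
\end{proof}

\begin{proof}[Proof of Prop. \ref{prop:ren}]
{\it Step 1: the squares.} Write $\cA_{xy}=\sum_{p,q}e^{ipx+iqy}\hat\cA_{pq}$, zero momenta included. The potential energy is the second term of $\cS$ plus
\[
\re\sum_{p,q}\hat w_p\av{\hat\Theta_{p+q}\Psi,\hat\cA_{pq}\Psi}-\frac12\Big(\int V_Nf^2\Big)\|\Theta\Psi\|^2 .
\]
For $|p|>P$ we have $\hat\cA_{pq}=a_qa_p$ in this sum. Since $\hat w_p=-2p^2\varphi_p$, these terms and $p^2\|a_p\Psi\|^2$ add up to
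\[
p^2\Big\|a_p\Psi-\varphi_p\sum_qa_q^\dagger\hat\Theta_{p+q}\Psi\Big\|^2-p^2\varphi_p^2\big(\|\Theta\Psi\|^2+X_p\big).
\]
The square is the one in $\cS$, and the $X_p$ are negligible by Lemma \ref{lm:neg}. By \eqref{eq:w}, the total coefficient of $\|\Theta\Psi\|^2$ is $-\hat w_0/2+\sigma$, where $\sigma=\sum_{|p|\le P}p^2\varphi_p^2\lesssim N^{-3/2}$. By \eqref{eq:Theta}, $\sigma\|\Theta\Psi\|^2-\sigma N^2\|\Psi\|^2$ is negligible.

Since $\sum_q\|\hat\cA_{pq}\Psi\|^2\le N\|a_p\Psi\|^2$, replacing $\hat w_p$ by $\tilde w_p$ costs
\[
\preceq N^{-3/2}K^{7/2}\|\Psi\|\av\cN^{1/2}\lesssim N^{-1/2}\av\cM .
\]
It remains to treat the kinetic energy of the modes $|p|\le P$ and
\begin{equation}\label{eq:rest}
\re\sum_{|p|\le P,\,q}\tilde w_p\av{\hat\Theta_{p+q}\Psi,\hat\cA_{pq}\Psi}-\frac{\hat w_0}2\|\Theta\Psi\|^2 .
\end{equation}

{\it Step 2: pairs with $|p|,|q|\le K$ or with a zero momentum.} By \eqref{eq:w}, these give $\hat w_0\re\av{\Theta\Psi,(G+2t\chi')\Psi}+O(\av\cN/N)$. With the last term of \eqref{eq:rest}, we obtain
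\[
\frac g{2N}\Big[\|(G+2t\chi')\Psi\|^2-\|(\psi^2-\vartheta)\Psi\|^2\Big].
\]
The first norm equals
\begin{align*}
&\av{s^2+4(N-\cN)(\cN-\cN_>)}+2\re\av{s\Psi,S\Psi}\\
&\qquad+4\re\av{t(\psi+\chi')\Psi,\psi^2\Psi}+\|\psi^2\Psi\|^2 .
\end{align*}
We drop $\chi'$ and replace $\cN$ by $\cN_l$, which produces $\av U$. The first term changes by $2N\cN_h+O(\cM\cN_h+N\cN_>)$. The operator $s$ changes by $O(\cN_h)$, which costs $O(\cM\cN_h)$. The operator $t$ changes by at most $\cN_h^{1/2}$. By Cauchy-Schwarz, this change and the term with $\chi'$ cost $\preceq NF\cN_h+F^{-1}\cQ$. Up to negligible terms, the contribution of this step is thus
\[
\frac g{2N}\av U-\frac g{2N}\|(\psi^2-\vartheta)\Psi\|^2+g\sum_{K<|p|\le P}\av{a_p^\dagger a_p}.
\]

{\it Step 3: one low and one high momentum.} Here $p+q\ne0$. The part $2t\psi+\vartheta$ of $\Theta$ involves only $|p|\le5K$. By \eqref{eq:theta}, it contributes at most
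\[
2\hat w_0\big|\av{\psi^\dagger(2t\psi+\vartheta)\Psi,\chi\Psi}\big|\preceq\av{F\cN_h}+N^{-1}\av{F^{-1}\cQ}.
\]
The part $2t\chi'$ contributes at most
\[
CN^{-1/2}\sum_{q\ {\rm low}}\ \sum_{|p|,|p+q|>K}\|\cM^{1/4}a_{p+q}\Psi\|\,\|\cM^{-1/4}a_qa_p\Psi\|\lesssim\av{F\cN_h}.
\]

{\it Step 4: two high momenta.} The constant $N$ in $\Theta$, the kinetic energy and the last term of Step 2 give
\[
\sum_{K<|p|\le P}\big[(p^2+g)a_p^\dagger a_p+N\tilde w_p\re a_pa_{-p}\big]=\sum_{K<|p|\le P}e_p(c_p^\dagger c_p-\nu_p^2).
\]
In the terms with $\Theta'$ we insert $a_qa_p=a_qc_p-\nu_p\delta_{q,-p}-\nu_pa_{-p}^\dagger a_q$. The first summand gives at most
\[
\frac1{16}\av\bD+CN^{-2}\sum_{K<|p|\le P}p^{-2}\|Z_p\|^2 .
\]
The last sum is negligible by \eqref{eq:Theta} and Lemma \ref{lm:neg}. The second summand gives $O(PN^{-1}\av\cM)$. The third gives at most
\[
CN^{-1}\|\nu\|_2\,\|\cM^{-1/4}\cN_h^{1/2}\Theta'\Psi\|\,\|\cM^{1/4}\cN_h^{1/2}\Psi\|\preceq\av{F\cN_h}.
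\]

{\it Step 5: conclusion.} The constants add up to
\[
\frac g2(N-1)-b_K+\sigma N^2-\sum_{K<|p|\le P}e_p\nu_p^2=E_*+O(N^{-1/2}),
\]
by \eqref{eq:w} and because the summands in $E_*$ are $O(|p|^{-4})$. Since $\ell^CK^{-1/2}$ is small, \eqref{eq:ren} follows. Finally, $\sum\omega_p\eta_p^2\lesssim N^{-3/2}$, so Lemma \ref{lm:neg} gives $\cS(\Psi)\ge\frac12\av\bD-\ell^C\av\cE$. With \eqref{eq:theta}, this proves \eqref{eq:lower}.
\end{proof}

\section{Trial states}

The next proposition is the upper bound matching \eqref{eq:lower}.

\begin{proposition}\label{prop:up}
Let $\rho\ge K^3$, $\rho^2\preceq K^3N$ and $|\lambda|\lesssim N^2$. There is a linear map $\Phi\mapsto\Psi\in\cF^{\le N}$, preserving total momentum, with the following property. Suppose that the unit vector $\Phi\in\cF_l$ is supported in
\begin{equation}\label{eq:supp}
\{\cN_l\le N-2\sqrt N,\ |\cK_l-\lambda|\preceq N\},
\end{equation}
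and that $\|\psi_{x_1}\cdots\psi_{x_r}\Phi\|\le\rho^{r/2}$ for $r\le4$ and all $x_i$. Then
\[
\av{\Psi,(H_N-E_*-\lambda)\Psi}\le\av{\Phi,(A_0-\lambda)\Phi}+\ell^C\big[\av{\Phi,(\cR+\cY/N)\Phi}+\rho N^{-1/2}\big].
\]
\end{proposition}

\begin{proof}
Note that $\rho\preceq N$, and put $\delta_0=\rho N^{-1/2}$. Let $\Omega\in\cF_h$ be the normalized vacuum of the $c_p$. We cut it off at $\cN_h\le\sqrt N$. This changes all quantities below by $O(e^{-c\sqrt N})$, and we do not display the change. We set $\Psi_0=\Phi\otimes\Omega$ and $\Psi=\Psi_0+\Psi_1$, where
\[
\Psi_1=\frac12\sum_{p,q}\eta_pa_p^\dagger a_q^\dagger\hat\Xi_{p+q},\qquad\Xi_x=\big(s-N+2t(\psi_x+\chi'_x)+\psi_x^2\big)\Psi_0 .
\]
Both created momenta exceed $P/2$.

{\it Step 1: bounds on $\Xi$.} We have $a_p\Omega=-\nu_pa_{-p}^\dagger\Omega$, and all moments of $\cN_h$ in $\Omega$ are bounded. Hence, in a product of fields $\chi$ acting on $\Omega$, an uncontracted field costs $\|\nu\|_2\lesssim1$. A contraction costs $\|\nu\|_1\lesssim N$, and only $O(P)$ if it involves $\chi'$. With the assumption on $\Phi$ and $\sum p^2\nu_p^2\lesssim N$, this gives, uniformly in all points and for $r\le2$,
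\begin{equation}\label{eq:Xi}
\begin{gathered}
\|(\cN_h+1)\ca_{x_1}\cdots\ca_{x_r}\Xi_x\|^2\preceq N^{r+1}\rho,\qquad\|(\cN_h+1)\psi_{x_1}\cdots\psi_{x_r}\Xi_x\|^2\preceq N\rho^{r+1},\\
\sum_{\rm high}p^2\|(\cN_h+1)c_p\Xi_x\|^2\preceq N^2\rho .
\end{gathered}
\end{equation}
Since $\|\eta\|_2^2\lesssim N^{-5/2}$, we get $\|\Psi_1\|^2\preceq\delta_0/N$ and $\av{\Psi_1,\cQ\Psi_1}\preceq\rho^2\delta_0/N$.

{\it Step 2: the first term of $\cS$.} We have $c_p\Psi=\eta_p\sum_qa_q^\dagger\hat\Xi_{p+q}+r_p$, with
\[
r_p=\frac12\sum_q(\eta_q-\eta_p)a_q^\dagger\hat\Xi_{p+q}+\frac12\sum_{p',q}\eta_{p'}a_{p'}^\dagger a_q^\dagger c_p\hat\Xi_{p'+q}.
\]
For $|k|\le P/2$, we claim that $\sum_pp^2|\eta_{p-k}-\eta_p|^2\lesssim N^{-3/2}$. For $|p|\le2P$ this follows from $|\eta_p|\lesssim N^{-2}$. For $|p|>2P$ we use
\[
|\varphi_{p-k}-\varphi_p|\lesssim\frac{|k|}{N|p|^3}+\frac{|\hat w_{p-k}-\hat w_p|}{p^2},\qquad\|(e^{ikx}-1)w\|_{H^{-1}}\lesssim\frac{|k|}N\|w\|_{6/5}\lesssim\frac1N .
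\]
By \eqref{eq:Xi}, it follows that $\sum p^2\|r_p\|^2\preceq\delta_0$, and then $\av\bD\preceq\delta_0$. Moreover,
\[
\Theta'\Psi=\Xi-(\psi^2-\vartheta)\Psi_0+\Theta'\Psi_1,\qquad\sum p^2\eta_p^2\lesssim1/N .
\]
By \eqref{eq:theta} and \eqref{eq:Theta}, the first term of $\cS$ is $\preceq\delta_0+\av{\Phi,\cY\Phi}/N$.

{\it Step 3: the second term of $\cS$.} Here $|x-y|\lesssim1/N$ and $\|V_N\|_1\lesssim1/N$. Vectors with squared norm $\preceq N\delta_0=\rho\sqrt N$ therefore contribute $\preceq\delta_0$. With $\check\varphi=\check\varphi(x-y)$,
\begin{align*}
(\cA_{xy}-f\Theta_y)\Psi_0={}&-\check\varphi\,\Xi_y+f(\psi_y^2-\vartheta_y)\Psi_0+(\chi_x\chi_y-N\check\varphi)\Psi_0\\
&+\big[t(\psi_x-\psi_y)+(\psi_x-\psi_y)\psi_y+\psi_x\chi_y+\chi_x\psi_y\big]\Psi_0\\
&+t(\chi_x+\chi_y-2\chi'_y)\Psi_0 .
\end{align*}
The second term contributes $O(\av{\Phi,\cY\Phi}/N)$. The third has norm $O(K)$, since $|\nu_p+N\varphi_p|\lesssim|p|^{-4}$ and $\sum_{\rm low}N|\varphi_p|\lesssim K$. By Bernstein's inequality, a difference $\psi_x-\psi_y$ gains a factor $K/N$, so the second line has squared norm $\preceq\rho$. The last line has squared norm $O(N/P)$.

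On $\Psi_1$, the operators $s$, $t\ca_x$, $t\ca_y$ and $f\Theta_y$ contribute $\preceq N\|\Psi_1\|^2$. With $h(x,y)=\frac12\check\eta(x-y)(\Xi_x+\Xi_y)$, the remaining term is
\[
\ca_x\ca_y\Psi_1=h(x,y)+\int\ca_u^\dagger\big[\ca_yh(x,u)+\ca_xh(y,u)\big]du+\frac12\iint\ca_u^\dagger\ca_v^\dagger\ca_x\ca_yh(u,v)\,du\,dv .
\]
By \eqref{eq:Xi}, the integrals have squared norm $\preceq\|\eta\|_2^2N^3\rho\lesssim\rho\sqrt N$. Finally, $\|\check\eta-\check\varphi\|_\infty\lesssim P/N$ and Bernstein's inequality give $\|h(x,y)-\check\varphi\,\Xi_y\|^2\preceq\rho$. The terms $\check\varphi\,\Xi_y$ thus cancel, and $\cS(\Psi)\preceq\delta_0+\av{\Phi,\cY\Phi}/N$.

{\it Step 4: the low momenta.} We have $\cK_l-\lambda\preceq N$ on $\Psi_1$, because $\Xi$ only removes low particles. Also $U\lesssim N^2+\cQ$ and $\cR\lesssim N^{-1/2}K^{-3}\cQ$. By Step 1,
\[
\av{\Psi_1,(A_0-\lambda)\Psi_1}\preceq\delta_0,\qquad\av{\Psi_1,\cR\Psi_1}\preceq\delta_0 .
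\]
In the cross term, only the component of $\Psi_1$ along $\Omega$ appears. By parity of $\cN_h$ and momentum conservation, only $\hat\Xi_0$ contributes to it. Its norm is therefore at most
\[
\Big\|\sum_p\eta_pa_pa_{-p}\Omega\Big\|\,\|\hat\Xi_0\|\lesssim N^{-3/2}\rho .
\]
Normal ordering and the assumptions on $\Phi$ give $\|(A_0-\lambda)\Phi\|\preceq N$, so the cross term is $\preceq\delta_0$. The claim now follows from \eqref{eq:ren}.
\end{proof}

\section{Counting eigenvalues}

We compare the counting functions of $H_N$ and $\bB$ in two regimes.

\begin{proposition}\label{prop:low}
Let $\ell=C_0$, $K\le N^\alpha$ with $\alpha$ small, and $\delta=K^CN^{-1/2}$ with $C$ large. For $\lambda\le K$ and large $N$,
\[
\sn(H_N-E_*,\lambda-\delta)\le\sn(\bB,\lambda),
\]
also within each sector of total momentum. If $K=N^\alpha$, then $\sn(\bB,\lambda)\le\sn(H_N-E_*,\lambda+\delta)$.
\end{proposition}

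In the second regime we fix $\alpha,\kappa>0$ and a temperature $T=1/\beta\ge N^\alpha$, and we choose
\begin{equation}\label{eq:par}
K=\sqrt T\log N,\quad\ell=(\log N)^4,\quad n=\sum_{\rm low}\frac1{e^{\beta p^2}-1},\quad\Sigma=\frac{gn^2}{2N}.
\end{equation}
We assume that $n\le(1-\kappa)N$. Let $Z=\tr e^{-\beta B}$.

\begin{proposition}\label{prop:high}
There is $\delta\preceq K^3N^{-1/2}+K^5N^{-1}$ such that, for $0\le\lambda\le N^2$ and with $r=O(N^{-\infty})Ze^{\beta\lambda}$,
\[
\sn(H_N-E_*+\Sigma,\lambda-\delta)-r\le\sn(\bB,\lambda)\le\sn(H_N-E_*+\Sigma,\lambda+\delta)+r .
\]
\end{proposition}

We extend $A_0$ and $A$ to $\cF_l$ by $\cK_l+2gN$ on $\{\cN_l>N\}$. The following lemma lets us combine a rough bound on all states with a precise bound on most states.

\begin{lemma}\label{lm:two}
Let $W$ be symmetric, $\theta,\Delta,\delta>0$ and $\sn(B+(1+\theta)W,\lambda-\Delta)\le r_1$. Suppose that $\|W\Phi\|\le\delta\|\Phi\|$ on a subspace of codimension at most $r_2$ in the range of $\1(B\le\lambda+\Delta/\theta)$. Then
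\[
\sn(B+W,\lambda-2\delta)\le\sn(B,\lambda)+r_1+r_2 .
\]
\end{lemma}

\begin{proof}
Consider a finite-dimensional space on which $B+W\le\lambda-2\delta$. Split its vectors as $\Phi=\Phi_1+\Phi_2$, with $\Phi_1=\1(B\le\lambda+\Delta/\theta)\Phi$. By imposing at most $\sn(B,\lambda)+r_1+r_2$ linear conditions, we achieve that $\|W\Phi_1\|\le\delta\|\Phi_1\|$, that $B>\lambda$ on $\Phi_1$, and that $B+(1+\theta)W>\lambda-\Delta$ on $\Phi_2$. Then
\[
(1+\theta)(B+W-\lambda)=\theta(B-\lambda)+B+(1+\theta)W-\lambda
\]
is positive on $\Phi_2$, and
\[
0\ge\av{\Phi,(B+W-\lambda+2\delta)\Phi}\ge\av{\Phi_1,(B-\lambda)\Phi_1}+\av{\Phi_2,(B+W-\lambda)\Phi_2}.
\]
This forces $\Phi=0$.
\end{proof}

For the rough bound we restore the zero mode. Let $\zeta=z_0+z$, and use coherent states also for $z_0$. On the $N$-particle sector, for any constant $u_0$,
\begin{equation}\label{eq:U}
U-\cY=\Op\Big(\int\mathfrak F\Big)+(u_0-4M-4)(N+M+1)+2(M+1)^2,
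\end{equation}
where $\mathfrak F=|\zeta|^4-u_0|\zeta|^2-y(z)$. Because of the Gamma distribution, the region $\|\zeta\|_2^2>4(N+M+1)$ contributes $O(e^{-cN})$. We may thus assume that $|z_0|\lesssim L/\ell$.

\begin{lemma}\label{lm:trunc}
Let $|z_0|,|\xi|,\sqrt{u_0}\lesssim L/\ell$ and $z=\xi+h$. Then $\mathfrak F$ does not increase if $h$ is replaced by $h_1=h\min(1,L/(2|h|))$. Moreover, $y(\xi+h_1)=0$.
\end{lemma}

\begin{proof}
We differentiate along a ray, at $|h|=r\ge L/2$. The first two terms of $\mathfrak F$ have derivative $4r^3+O(Lr^2/\ell)$. The derivative of $y$ is at most $4|z|^2(|z|-L)_+\le4r^3-2Lr^2$. Hence $\mathfrak F$ increases along the ray. The second claim follows from $|\xi+h_1|\le L$.
\end{proof}

\begin{proof}[Proof of Prop. \ref{prop:low}]
With $\xi=0$ and $u_0=2N$, Lemma \ref{lm:trunc} gives $\mathfrak F\ge-N^2$. Hence $U-\cY\ge N^2-CNK^3$, and \eqref{eq:R} yields $A\ge\frac12\cK_l-K^5$. Let $W=A-B$. Since $B\lesssim\cK_l+K^3$, we have $B+(1+\theta)W\ge-CK^5$ for a small constant $\theta$.

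Now $\cY\le\cQ\lesssim K^3\cM_l^2$, and $\|\cM_l^k\Phi\|\le C_k\|(B+K^3)^k\Phi\|$ for every $k$. With \eqref{eq:A0B}, we get
\[
\|(A_0-B)\Phi\|+\|\cR\Phi\|+N^{-1}\|\cY\Phi\|\le K^CN^{-1/2}\|(B+1)^2\Phi\| .
\]
Lemma \ref{lm:two} thus applies with $r_1=r_2=0$. The operator $\bD$ has a gap of order $K^2$, and $B$ and $\bB$ have the same eigenvalues below $K$. The first claim therefore follows from \eqref{eq:lower}. All operators involved commute with the total momentum.

For the second claim, we project the range of $\1(B\le\lambda)$ onto $\{\cN_l\le\sqrt N\}$. This changes vectors by $O(N^{-\infty})$. Then we apply Prop. \ref{prop:up} with $\rho=CK^6$ and the min-max principle.
\end{proof}

From now on we use the parameters \eqref{eq:par}, so that $K^2\preceq T$. We put $W=A+\Sigma-B$ and $v=M+n$.

\begin{lemma}\label{lm:rough}
There are a constant $\theta>0$ and $\Delta\preceq T$ such that, for all $\lambda$,
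\[
\sn(B+(1+\theta)W,\lambda-\Delta)\le e^{-\ell}Ze^{\beta\lambda}.
\]
\end{lemma}

\begin{proof}
{\it Step 1: typical fields.} Let $\Gamma_0=e^{-\beta\cK_l}/Z_0$ be the free Gibbs state. Under its Husimi measure $\pi^{-M}\langle z|\Gamma_0|z\rangle dz$, the $z_p$ are independent complex Gaussians with variances $v_p=(1-e^{-\beta p^2})^{-1}\lesssim K^2/p^2$, and $\sum v_p=v$. By Hausdorff-Young, the covariance $c(x)=\sum v_pe^{ipx}$ satisfies
\begin{equation}\label{eq:cov}
\|c\|_\infty\lesssim K^3,\qquad\|c\|_2^2\lesssim K^4,\qquad\|c\|_3^3\preceq K^6,\qquad\int c=0 .
\end{equation}
Consider the Wick monomials
\[
\mathfrak m_2\in\{\xi^2,|\xi|^2-v\},\qquad\mathfrak m_3=(|\xi|^2-2v)\xi,\qquad\mathfrak m_4=|\xi|^4-4v|\xi|^2+2v^2 .
\]
Each Fourier coefficient of $\mathfrak m_r$ has second moment at most $r!\|c\|_r^r$. Hence there is a closed, phase invariant set $\mathcal T$, of probability at least $1/2$, on which
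\begin{gather*}
\|\xi\|_\infty\lesssim L/\ell,\quad\|\xi\|_{H^{-1}}\preceq K,\quad\|\mathfrak m_2\|_{H^{-1}}\preceq K^{5/2},\quad\|\mathfrak m_3\|_{H^{-1}}\preceq K^{7/2},\\
\Big|\int\mathfrak m_2\Big|\preceq K^2,\quad\Big|\int\mathfrak m_3\Big|\preceq K^3,\quad\Big|\int\mathfrak m_4\Big|\preceq K^5 .
\end{gather*}
Write $z=\xi+h$, with $\xi\in\mathcal T$ minimizing $d^2=T\sum|h_p|^2/v_p$. Then $\|h\|_2\lesssim d$ and $\|\nabla h\|_2\preceq d$. Let $\cD=\Op(d^2)$.

For a standard Gaussian vector and a set of probability at least $1/2$, Maurey's inequality \cite{Mau} states that $\mathbb E\,e^{{\rm dist}^2/4}\le2$. In our case this reads $\mathbb E\,e^{\beta d^2/2}\le2$. Relative entropy decreases when we pass to Husimi measures. Every state $\Gamma$ therefore satisfies
\[
S(\Gamma|\Gamma_0)\ge\frac\beta2\tr\Gamma\cD-\log2 .
\]
Taking normalized projections for $\Gamma$, we obtain
\begin{equation}\label{eq:ent}
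\sn(\cK_l-\cD/2,\lambda)\le2Z_0e^{\beta\lambda}.
\end{equation}

{\it Step 2: the interaction.} We use \eqref{eq:U} with $u_0=4v+2N_0$ and $N_0=N-n$. By Lemma \ref{lm:trunc}, we can replace $h$ by $h_1$. The function $u=z_0+h_1$ satisfies $|u|\le L$ and $|\nabla u|\le|\nabla h|$. Expanding $\zeta=u+\xi$, we find
\begin{align*}
\mathfrak F\ge{}&(|u|^2-N_0)^2-N_0^2-2v^2-2N_0v+4(|u|^2-N_0)\re\bar u\xi\\
&+(4|u|^2-2N_0)(|\xi|^2-v)+2\re\bar u^2\xi^2+4\re\bar u\,\mathfrak m_3+\mathfrak m_4 .
\end{align*}
We drop the first term. In the terms containing $\xi$ we use
\[
\Big|\int\mathfrak m\,\phi\Big|\lesssim\Big|\int\mathfrak m\Big|\,\|\phi\|_\infty+\|\mathfrak m\|_{H^{-1}}\|\nabla\phi\|_2 .
\]
Since $\int\xi=0$ and $K^3,L^2\preceq N$, their integral is $\preceq N(K^2+Kd)$ in modulus. The constants, together with those in \eqref{eq:U}, add up to $N^2+2nN-n^2+O(N+M)$.

By \eqref{eq:R} and $\|z\|_\infty^2\preceq K^3+Kd^2$, we also have $\cR\preceq K^{3/2}+K^{-1/2}\cD$ on $\cF_l^{\le N}$. Thus
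\[
A+\Sigma-\cK_l\ge gn-\ell^CK^2-\cD/8 ,
\]
and this is trivially true on $\{\cN_l>N\}$.

{\it Step 3: conclusion.} The symbol of $B-\cK_l$ is $g(\|z\|_2^2-M+\re\int z^2)+b_K$. Inserting $z=\xi+h$ gives $B-\cK_l\le gn+\ell^CK^2+C\cD$. For small $\theta$, we conclude that
\[
B+(1+\theta)W\ge\cK_l-\cD/2+gn-\ell^CK^2 .
\]
The Gibbs variational principle gives $Z\ge Z_0e^{-\beta(gn+b_K)}$, so the claim follows from \eqref{eq:ent}.
\end{proof}

\begin{lemma}\label{lm:typ}
Let $\Delta_1\preceq T$ and fix $D>0$. For every $\lambda$, the range of $\1(B\le\lambda+\Delta_1)$ has a subspace of codimension $O(N^{-\infty})Ze^{\beta\lambda}$ whose unit vectors satisfy
\begin{gather*}
\|(A_0+\Sigma-B)\Phi\|+\|\cR\Phi\|+N^{-1}\|\cY\Phi\|\preceq K^3N^{-1/2}+K^5N^{-1},\\
\|\psi_{x_1}\cdots\psi_{x_r}\Phi\|^2\preceq K^{3r}\quad(r\le4),\qquad\|\1(\cN_l>N-2\sqrt N)\Phi\|\le N^{-D}.
\end{gather*}
\end{lemma}

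\begin{proof}
The Husimi measure of $e^{-\beta B}/Z$ is centered, Gaussian and translation invariant, with
\[
\mathbb E|z_p|^2=\frac12+\frac{p^2+g}{2\eps_p}\coth\frac{\beta\eps_p}2=v_p+O\Big(\frac{K^2}{|p|^4}\Big),\qquad\mathbb E\,z_pz_{-p}=O\Big(\frac{K^2}{|p|^4}\Big).
\]
Both covariance functions satisfy \eqref{eq:cov}. By Wick's theorem, the bounds
\[
\big|\|z\|_2^2-v\big|+\Big|\int z^2\Big|\preceq K^2,\qquad\Big|\int|z|^2z\Big|\preceq K^3,\qquad\big|\|z\|_4^4-2v^2\big|\preceq K^5
\]
hold in mean square. A Gaussian polynomial of degree at most four exceeds $u$ times its $L^2$ norm with probability at most $Ce^{-c\sqrt u}$ \cite[Chapter 6]{Jan}. After increasing the powers of $\ell$, the bounds thus fail with probability at most $e^{-\beta\Delta_1-\ell}$. The same is true for $\|z\|_\infty^2\preceq K^3$.

It is also true for $\int y(z)\preceq K^4$. Indeed, $y\le4(|z|-L/2)_+^4$. The function $\|(|z|-L/2)_+\|_4$ has median zero and, by Sobolev's inequality, Lipschitz constant $O(K)$ in the standard Gaussian variables. Gaussian concentration applies.

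Let $\mathcal B$ be the set where one of these bounds fails, and let $\mathcal Z=\Op((N+\|z\|_\infty)^C\1_{\mathcal B})$. By the above estimates,
\[
\tr\1(B\le\lambda+\Delta_1)\mathcal Z\le e^{\beta(\lambda+\Delta_1)}\tr e^{-\beta B}\mathcal Z=O(N^{-\infty})Ze^{\beta\lambda}.
\]
By Markov's inequality, $\mathcal Z\le N^{-2D-10}$ on a subspace of the required codimension. There, by \eqref{eq:AW}, the norm $\|\Op(\ff)\Phi\|$ of each symbol below is bounded by the supremum of $|\ff|$ outside $\mathcal B$, up to an error $N^{-D-1}$.

The operators $\cN_l^2$ and $\int\psi_x^{\dagger2}\psi_x^2$ have the symbols
\[
(\|z\|_2^2-M)^2-\|z\|_2^2,\qquad\|z\|_4^4-4M\|z\|_2^2+2M^2 .
\]
Outside $\mathcal B$ these equal $n^2$ and $2n^2$, up to $\ell^CK^5$. Their contribution to \eqref{eq:A0B} thus cancels $\Sigma$. The terms with $s-N=O(\cM_l)$ are controlled by $S\cM_l$ and its adjoint, with symbol $\|z\|_2^2\int z^2=O(\ell^CK^5)$. The symbol of $\cC$ is $\int|z|^2z$. Moreover, $\|\cR\Phi\|\lesssim N^{-1/2}K^{-3}\|\cQ\Phi\|$.

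Finally, the Gamma distribution gives $\cM_l^2\1(\cN_l\ge m)\lesssim\Op(\|z\|_2^4\1(\|z\|_2^2\ge m+M))$. For $m=N-2\sqrt N$, this symbol is supported in $\mathcal B$, because $n\le(1-\kappa)N$. This proves the last bound and controls the terms of $A_0-B$ that involve $\{\cN_l>N\}$.
\end{proof}

\begin{proof}[Proof of Prop. \ref{prop:high}]
Consider independent geometric occupation numbers with weights $e^{-\beta\eps_pn_p}$. The probability that a high mode is occupied, or that $\sum n_p>N$, is $O(N^{-\infty})$. Hence
\begin{equation}\label{eq:same}
\sn(\bB,\lambda),\quad\sn(B,\lambda),\quad\sn(\bB_\infty,\lambda)\quad\text{differ by at most }r,
\end{equation}
where $\bB_\infty=\sum\eps_pa_p^\dagger a_p$ on all of $\cF$.

Lemmas \ref{lm:two}, \ref{lm:rough} and \ref{lm:typ} give, for every real $\lambda$,
\[
\sn(A+\Sigma,\lambda-\delta)\le\sn(B,\lambda)+O(N^{-\infty})Ze^{\beta\lambda}.
\]
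Let $0=d_0<d_1\le\dots$ be the eigenvalues of $\bD/4$. Since $\beta K^2=(\log N)^2$, we have $\sum_{i\ge1}e^{-\beta d_i}=O(N^{-\infty})$. We apply the last inequality at the points $\lambda-d_i$ and sum over $i$. Using $\sn(B,\lambda-d_i)\le Ze^{\beta(\lambda-d_i)}$ for $i\ge1$ and \eqref{eq:lower}, we obtain the first claim.

For the second claim, let $\cN'$ be the number of quasi-particles of $B$. We intersect the subspace of Lemma \ref{lm:typ}, for $\Delta_1=0$, with $\{B\ge\lambda-N,\ \cN'\le N\}$. The total loss in dimension is at most $r$. The operator $B-\cK_l$ is bounded by $C(\cN'+K^3)$. It changes $\cN'$ by at most $2$ and $B$ by at most $CK^2$. Hence, on the resulting subspace,
\[
\|(\cK_l-\lambda)^k\Phi\|\le(C\ell N)^k\|\Phi\|\qquad(k\le K).
\]
Projecting onto \eqref{eq:supp} therefore changes these vectors by $O(N^{-D})$. For large $D$ this preserves the bounds of Lemma \ref{lm:typ}, since all operators involved are bounded by $N^C\cM_l^2$ and $\|\cM_l^4\Phi\|\le N^C\|\Phi\|$. We apply Prop. \ref{prop:up} with $\rho=\ell^CK^3$, at the energy $\lambda-\Sigma+\delta$. For a suitable $\delta$ its right-hand side is negative on the whole subspace, and the min-max principle concludes the proof.
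\end{proof}

\section{Density of the Bogoliubov levels}

The first lemma shows that the error $r$ in Prop. \ref{prop:high} is harmless. It needs no arithmetic condition on $g$.

\begin{lemma}\label{lm:dense}
Fix $D>0$. Let $T$ be large, $\mu=\sum_{p\ne0}\eps_p(e^{\beta\eps_p}-1)^{-1}$, $|x-\mu|\le1$ and $T^{-D}\le\epsilon\le1$. Then $\bB_\infty$ has at least
\[
c\,\epsilon\,T^{-7/4}e^{\beta\mu}\tr e^{-\beta\bB_\infty}
\]
eigenvalues in $[x-\epsilon,x+\epsilon]$.
\end{lemma}

\begin{proof}
Let $X=\sum\eps_pn_p$, with independent geometric variables $n_p$ of mean $\gamma_p=(e^{\beta\eps_p}-1)^{-1}$. It suffices to show that $\mathbb P(|X-x|\le\epsilon)\gtrsim\epsilon/\sigma$, where $\sigma^2=\operatorname{Var}X\asymp T^{7/2}$. The third absolute moments of the summands add up to $O(T^{9/2})=o(\sigma^3)$, so the central limit theorem holds. The characteristic function satisfies
\[
|\phi(\tau)|^{-2}=\prod_p\big(1+4\gamma_p(1+\gamma_p)\sin^2(\tau\eps_p/2)\big).
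\]
Let $\tau>0$. The modes with $\eps_p\le\min(T,1/\tau)$ give $|\phi|\le e^{-c\sigma^2\tau^2}$ for $\tau\le1/T$, and $|\phi|\le e^{-cT}$ for $1/T\le\tau\le T^{-9/10}$.

For $T^{-9/10}\le\tau\le T^{D+1}$, fix an integer $k\ge4D+4$ and put
\[
R=\max\big(T^{1/(20(k+4))},\,C_2\tau^{1/(k+2)}\big)\le T^{1/4},
\]
with $C_2$ large. We have $\eps_p=p^2+g-g^2/(2p^2)+O(|p|^{-4})$, and this expansion can be differentiated. Hence $|\partial_1^k\eps_p|\asymp R^{-k-2}$ for $R\le|p|\le2R$ in a narrow cone around the first axis.

This region contains at least $cR^3$ disjoint strings of $k+1$ consecutive lattice points in the first direction. On each string, the $k$-th difference of $\tau\eps_p$ has modulus comparable to $\tau R^{-k-2}$ and less than $\pi$. At one point of the string, $\tau\eps_p$ is therefore at distance $\gtrsim\tau R^{-k-2}$ from $2\pi\mathbb Z$. There, $\gamma_p|\sin(\tau\eps_p/2)|\gtrsim T\tau R^{-k-4}\gtrsim1$. Thus $|\phi(\tau)|\le e^{-cR^3}=O(T^{-\infty})$.

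Now take $m(u)=(1-u^2)(\sin bu)^4/(bu)^4$, with $b$ so large that $\int m>0$. Then $m\le\1_{[-1,1]}$, and $\hat m$ has compact support. By Fourier inversion and dominated convergence,
\[
\mathbb P(|X-x|\le\epsilon)\ge\mathbb E\,m\Big(\frac{X-x}\epsilon\Big)=\frac\epsilon{\sqrt{2\pi}\,\sigma}\Big(\int m+o(1)\Big).\qedhere
\]
\end{proof}

At very high energies a combinatorial argument suffices.

\begin{lemma}\label{lm:double}
Let $\lambda\ge c_0N^{5/3}$, with $c_0>0$ fixed. On $L^2_s(\Lambda^N)$ we have $\sn(\cK,\lambda')\ge2\sn(\cK,\lambda)$ for $\lambda'=\lambda(1+CN^{-1}\log N)$.
\end{lemma}

\begin{proof}
We count multisets $\omega$ of $N$ momenta with energy at most $\lambda$. Let $D(\omega)$ be the number of distinct momenta in $\omega$. Placing $cN$ particles at distinct points of $\{p^2\le\lambda/N\}$ and the others at zero shows that
\[
\log\sn(\cK,\lambda)\gtrsim N\log(2+\lambda^{3/2}N^{-5/2}).
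\]
At most $(CN\lambda^{3/2})^{D_0}$ multisets have $D(\omega)\le D_0$. Hence, for $D_0=cN/\log N$, at least half of them have $D(\omega)>D_0$.

In such an $\omega$, at least $D(\omega)/2$ of the occupied momenta satisfy $p^2\le2\lambda/D_0$. Move one particle from such a $p$ to $3p+2\pi e$, with $e\in\{-1,0,1\}^3$. The new multiset $\omega'$ has energy at most $\lambda'$. Give this move the weight $1/D(\omega)\le2/D(\omega')$. The total weight is at least $\frac{27}4\sn(\cK,\lambda)$. A move is determined by $\omega'$ and its target point, so the total weight is at most $2\sn(\cK,\lambda')$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:corr}}

\begin{proof}[Proof of Theorem \ref{thm:corr}]
For small $\alpha'>0$, Prop. \ref{prop:low} with $K=N^{\alpha'}$ gives
\[
\lambda_j=E_*+\mu_j+O(N^{C\alpha'-1/2})\qquad\text{if }\mu_j\le N^{\alpha'}.
\]
This includes $j=1$ and proves \eqref{eq:corr} in this range.

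For $\mu_j>N^{\alpha'}$, choose $T$ such that $\mu=\mu_j$ in Lemma \ref{lm:dense}. Comparing sums with integrals,
\[
\mu_j=6\pi\zeta(5/2)(T/4\pi)^{5/2}+O(T^2),\qquad n=\zeta(3/2)(T/4\pi)^{3/2}+O(T).
\]
Thus $n=c_*\mu_j^{3/5}+O(\mu_j^{2/5})$, and Prop. \ref{prop:high} applies. By Lemma \ref{lm:dense} and \eqref{eq:same}, each interval of length $1/N$ near $\mu_j$ contains many more than $r$ eigenvalues of $\bB$. Hence
\[
\sn(\bB,\mu_j-2/N)+r<j\le\sn(\bB,\mu_j+2/N)-r .
\]
Prop. \ref{prop:high} now yields $|\lambda_j-E_*+\Sigma-\mu_j|\le\delta+2/N$. It remains to note that
\[
\Sigma=\frac{4\pi\fa c_*^2}N\mu_j^{6/5}+O\Big(\frac{\mu_j}N\Big),\qquad\delta\le(\log N)^C\Big[\frac{\mu_j^{3/5}}{\sqrt N}+\frac{\mu_j}N\Big],
\]
and that $E_N=E_*+O(N^{C\alpha'-1/2})$, with $\alpha'$ arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
If $c_*\mu_j^{3/5}\le N/2$, then $\mu_j^{6/5}/N\lesssim N^{-2/3}\mu_j$, and the claim follows from Theorem \ref{thm:corr}.

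Otherwise, let $k_j$ be the $j$-th eigenvalue of $\cK$. We have $0\le\mu_j-k_j\le gN$, $0\le E_N\lesssim N$ and $\lambda_j\ge k_j$. In the occupation number basis, the diagonal entries of the potential energy are at most $N\|V\|_1$. By Markov's inequality, the potential energy is at most $2N\|V\|_1$ on a subspace of at least half the dimension of the range of $\1(\cK\le\lambda')$. With Lemma \ref{lm:double}, applied at $\lambda=k_j$, we get $\lambda_j\le\lambda'+2N\|V\|_1$. Thus
\[
|\lambda_j-E_N-\mu_j|\lesssim N+N^{-1}\mu_j\log N\lesssim N^{-2/3}\mu_j .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
We use the limiting dispersion, which differs from $\eps_p$ by $O(1/N)$. With $b=4\fa/\pi=7+\sqrt{145}$, its value at $2\pi m$ is $4\pi^2|m|\sqrt{m^2+b}$. Let
\[
p=2\pi(1,0,0),\qquad q=2\pi(1,1,0),\qquad k=p+q .
\]
Since $b^2-14b-96=0$, we have the resonance $\eps_k=\eps_p+\eps_q$.

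The vector $\mathbf v=(\sqrt{1+b},\sqrt{4+2b}-\sqrt{1+b},0)$ satisfies $\mathbf v\cdot m\le|m|\sqrt{m^2+b}$ on $\mathbb Z^3$, with equality at $m=(2,1,0)$. For $m^2\ge6$ this follows from $\mathbf v^2<6+b$, and the five remaining shells are checked directly. Hence, for $i\in\mathbb N$, the lowest Bogoliubov level with total momentum $(2i+1)k$ is $\mu=(2i+1)\eps_k$. By Prop. \ref{prop:low} with $K=N^\alpha$, the lowest eigenvalue $E$ of $H_N$ in this sector satisfies $E-E_N\ge\mu-o(1)$.

For an upper bound, we take $\ell=C_0$ and keep $K$ and $i$ fixed. The quasi-particle operators $d_p$ of $B$ are defined by
\[
a_p=\tfrac12(r_p^{-1/2}+r_p^{1/2})d_p-\tfrac12(r_p^{-1/2}-r_p^{1/2})d_{-p}^\dagger,\qquad r_p=\frac{|p|}{\sqrt{p^2+2g}} .
\]
Inserting this, we find that the coefficient of $d_k^\dagger d_pd_q$ in $\cC+\cC^\dagger$ is
\[
\mathfrak g=\frac{3r_pr_qr_k+r_p+r_q-r_k}{2\sqrt{r_pr_qr_k}} .
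\]
It is positive, because $|p|,|q|\le|k|\le|p|+|q|$ implies $r_k\le r_p+r_q$.

Let $\Phi$ be the normalized difference of the quasi-particle states with occupation numbers $(n_k,n_p,n_q)=(i+1,i,i)$ and $(i,i+1,i+1)$. By \eqref{eq:A0B} and \eqref{eq:R}, for $i\ge K^5$,
\begin{gather*}
\av{\Phi,A_0\Phi}=\mu-g\,\mathfrak g\,(i+1)^{3/2}N^{-1/2}+O_{K,i}(N^{-1}),\\
\av{\Phi,(\cR+\cY/N)\Phi}\le CK^{-1/2}i^{3/2}N^{-1/2}+O_{K,i}(N^{-1}).
\end{gather*}
After an exponentially small cutoff, Prop. \ref{prop:up} applies with $\rho=CK^3i$. Also, $E_N\ge E_*-K^CN^{-1/2}$ by Prop. \ref{prop:low}. We first choose $K$ large. Then, for all sufficiently large $i$ and for $N\ge N(i)$,
\[
E-E_N\le\mu-c\,\mu^{3/2}N^{-1/2},
\]
with $c>0$ independent of $i$.

Thus $E-E_N\to\mu$. By part (i) and the discreteness of the Bogoliubov spectrum, $E=\lambda_{j'}$ with $\mu_{j'}=\mu$ for large $N$. The first index $j$ with $\mu_j=\mu$ does not depend on $N$ for large $N$, and it satisfies $\lambda_j\le E$. Since $i$ can be any large integer, the proof is complete.
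\end{proof}

\end{document}
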